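# Global solutions and exponential mixing for the 2D Navier–Stokes equations with noise rougher than white

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equations with additive noise $G\,dW$, on a bounded Lipschitz domain with no-slip boundary condition or on the torus. Let $A$ be the Stokes operator. We prove global well-posedness and the existence of an invariant measure whenever $G$ maps into $D(A^\gamma)$ for some $\gamma>-1/8$. For non-degenerate noise we prove exponential mixing in total variation. The range includes space-time white noise and strictly rougher noises, of any intensity. The main tool is an a priori estimate in which the energy is replaced by a relative entropy of the law of the solution.

## 1. Introduction

Let $D$ be a bounded Lipschitz domain in $\mathbb R^2$ with the no-slip condition, or the torus $\mathbb T^2$ with the mean-zero condition. Let $H$ be the usual space of solenoidal $L^2$ fields, with norm $\|\cdot\|$. Let $A$ be the Stokes operator, with eigenpairs $(\lambda_k,e_k)$. Put $\mathcal H^s=D(A^{s/2})$ and $\|x\|_s=\|A^{s/2}x\|$, and define
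$$\langle B(x,y),\phi\rangle=-\int (x\cdot\nabla\phi)\cdot y,\qquad B(x)=B(x,x),\qquad \mathcal B(x,y)=B(x,y)+B(y,x).$$
We consider
$$du+(Au+B(u))\,dt=f\,dt+G\,dW,\qquad u(0)=x,\tag{1.1}$$
where $f\in\mathcal H^{-1}$ and $W$ is a two-sided cylindrical Wiener process on $H$. Our hypotheses are:

* **(G)** $G:H\to\mathcal H^r$ is bounded for some $r\in(-\frac14,1]$.
* **(ND)** $\mathcal H^\rho\subset\operatorname{Ran}G$ for some $\rho\le1$ with $\rho<1+r$.

Both hold for $G=\sigma A^{-\gamma}$ with $\sigma\neq0$ and $-\frac18<\gamma\le\frac12$. Space-time white noise is the case $\gamma=0$.

### Known results

*Bounded domains.* Flandoli [Fl] constructed solutions and an invariant measure for $r>\frac12$. Brzeźniak and Li [BL] treated rougher noises for which the linear solution is $L^4$-valued. For $\rho=1$ and $r>\frac34$, uniqueness of the invariant measure is due to Flandoli–Maslowski [FM] and Ferrario [Fo], and exponential mixing to Goldys–Maslowski [GM]. Ferrari [Fe] reached $r>\frac12$. He proved continuity of paths in $\mathcal H^s$ for $s<r$, uniqueness of the invariant measure, and convergence in total variation without a rate. Global well-posedness for white noise on smooth domains is the subject of work in progress by Brzeźniak, Chen and Rosati [C].

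*The torus.* Da Prato and Debussche [DD] treated exact white noise by means of its explicit Gaussian invariant measure. Hairer and Rosati [HR] proved global well-posedness for perturbations of white noise. Hairer and Zhao [HZ] obtained an invariant measure, stretched exponential tails and exponential mixing for translation-invariant noise with $r=\rho=0$, provided the noise is small at high frequencies. They ask whether an invariant measure exists without this smallness [HZ, Remark 1.4], and they note that their method needs the divergence of $u\otimes u$ to be only logarithmic. For rougher noise, convex integration gives non-unique global solutions [LZ].

### Notion of solution

Let $\Pi_N$ be the projection onto $\operatorname{span}\{e_k:\lambda_k\le N^2\}$. Set
$$z(t)=\int_{-\infty}^te^{-(t-t')A}G\,dW(t'),\quad z_N=\Pi_Nz,\quad \mathfrak c_N=\mathbb EB(z_N),\quad \mathcal W_N=B(z_N)-\mathfrak c_N .$$
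The limit $\mathcal W=\lim\mathcal W_N$ exists (Lemma 3). Following [DD], for $u=z+v$ we put ${:}B(u){:}=B(v)+\mathcal B(z,v)+\mathcal W$ and study
$$du+(Au+{:}B(u){:})\,dt=f\,dt+G\,dW,\qquad u(0)=x.\tag{1.2}$$
Write $\mathbb X(I)=L^4(I;L^4\cap\mathcal H^{1/4})$ and $\mathcal Ih(t)=\int_0^te^{-(t-t')A}h(t')\,dt'$. A *solution* on $[0,T]$ is a process $u=z+v$ with $v\in\mathbb X(0,T)$ and
$$v=e^{-tA}(x-z(0))+\mathcal I\big(f-{:}B(u){:}\big).$$

The state space $\mathcal X$ is the closure of $H$ in the Banach space of those $x\in\mathcal H^{-2}$ for which $\|x\|_{\mathcal X}:=\|e^{-tA}x\|_{\mathbb X(0,\infty)}$ is finite. Similarly to [HZ], we measure size by
$$V(x)=2+\inf\{\|x_1\|:\ x_1\in H,\ \|x-x_1\|_{\mathcal X}<1\}.$$
This function is finite and upper semicontinuous on $\mathcal X$, and $V(x)\le2+\|x\|$ on $H$.

### Results

**Theorem 1.** *Assume (G).*

**(a)** *For every $x\in\mathcal X$, equation (1.2) almost surely has a unique global solution, and $u\in C([0,\infty);\mathcal X)$. The solutions define a Feller Markov semigroup $P_t$ on $\mathcal X$.*

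**(b)** *For every $s<r$, almost surely $u\in C((0,\infty);\mathcal H^s)$. Continuity extends to $t=0$ if $x\in\mathcal X\cap\mathcal H^s$.*

**(c)** *An invariant probability measure exists. Every invariant probability measure $\mu$ satisfies $\mu(\mathcal H^s)=1$ for $s<r$, and $\int\exp(V^c)\,d\mu<\infty$ for some $c>0$.*

**(d)** *If (ND) also holds, then $\mu$ is unique and is equivalent to $P_t(x,\cdot)$ for all $t>0$ and $x\in\mathcal X$. Moreover,*
$$\|P_t(x,\cdot)-\mu\|_{TV}\le CV(x)e^{-ct}.$$

In the standard cases no renormalisation is needed.

**Proposition 2.** *Assume (G).*

1. *If $r>0$, then $B(u)={:}B(u){:}+\bar{\mathfrak c}$, where $\bar{\mathfrak c}=\mathbb EB(z)\in\mathcal H^{-1}$.*
2. *If $D=\mathbb T^2$ and the noise is translation invariant in law, then $\mathfrak c_N=0$ for all $N$. We set $\bar{\mathfrak c}=0$.*
3. *Let $D$ be a Lipschitz domain and $G=\sigma A^{-r/2}$ with $-\frac14<r\le0$. There is $\bar{\mathfrak c}\in\mathcal H^{-1}$, depending only on $D$ and $G$, such that for radial mollifiers $\varrho_\varepsilon$ and solenoidal $\phi\in C_c^\infty(D)$,*
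$$\int_0^T\langle B(\varrho_\varepsilon*u),\phi\rangle\,dt\longrightarrow\int_0^T\langle{:}B(u){:}+\bar{\mathfrak c},\phi\rangle\,dt\quad\text{in probability.}$$

In these cases (1.1) is (1.2) with $f$ replaced by $f-\bar{\mathfrak c}$, so Theorem 1 applies to (1.1) itself.

The new content is as follows.

* The regularity and ergodicity theorems of [Fe] extend from $r>\frac12$ to $r>-\frac14$, and the convergence becomes exponential.
* The smallness condition of [HZ] is removed, which answers the question raised there.
* To our knowledge, this is the first global well-posedness result for noise rougher than white, even on the torus. It is also the first ergodicity result for white noise with the no-slip condition.

We do not claim that the threshold $-\frac14$ or the tail exponent is optimal.

### Method

Add independent spatial noise to a Galerkin solution $U$ and call the result $Y$. We differentiate in time the entropy of the law of $Y$ relative to spatial white noise. The cubic term cancels, as in the energy identity. What remains is controlled by the conditional covariance of $U$ given $Y$. That covariance is in turn controlled by the derivative of the dissipation with respect to the level of the added noise, so averaging over the level absorbs it. For forcing truncated at frequency $N$, this gives a bound that is polynomial in $\log N$ (Section 4). A deterministic regularity criterion (Section 3) then allows us to remove the truncation (Section 5).

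The identities used in Section 4 are variants of Tweedie's formula [Ef] and of identities familiar from Gaussian channels [GSV] and stochastic localisation [El]. The frequency splittings are inspired by [HR] and [HZ].

## 2. Preliminaries and local theory

The positive constants $c,C,p$ depend only on $D,G,f$ and the fixed exponents. They may change from line to line, but never depend on a truncation level.

After rescaling, we regard a bounded domain $D$ as a subset of $\mathbb T^2$ and extend fields by zero. The min-max principle gives $\lambda_k\ge ck$. By [GT, Theorem 1.3], $\mathcal H^s$ embeds in $H^s(D)$ for $0\le s<\frac32$. Hence
$$\mathcal H^s\hookrightarrow H^s(\mathbb T^2),\qquad 0\le s<\tfrac32.\tag{2.1}$$
Indeed, for $s\le1$ this follows by interpolation, and for $s>1$ the gradient extends by zero because $s-1<\frac12$. In particular $\mathcal H^{1/2}\subset L^4$, and point evaluations are uniformly bounded on $\mathcal H^s$ for $s>1$.

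If $r>0$, set $\beta=0$. If $r\le0$, fix $\beta\in(-r,\frac14)$, with $\beta\le1-\rho$ when (ND) is assumed. Fix a small $\delta>0$ such that $\kappa:=\beta-4\delta>-r$. Then $G:H\to\mathcal H^{-\kappa}$ is bounded.

### Products and heat estimates

Let $\mathcal C=B^{-\beta}_{\infty,1}(\mathbb T^2)$, with norm $\sum_j2^{-j\beta}\|\Delta_j\zeta\|_{L^\infty}$. Taking finite differences of a product gives
$$\|\Delta_j(gh)\|_{L^1}\le C2^{-j\beta}\big(\|g\|_{L^2}\|h\|_{H^\beta}+\|g\|_{H^\beta}\|h\|_{L^2}\big).$$
By duality and (2.1),
$$|\langle\mathcal B(\zeta,v),\phi\rangle|\le C\|\zeta\|_{\mathcal C}\big(\|v\|\,\|\phi\|_{1+\beta}+\|v\|_\beta\|\phi\|_1\big).\tag{2.2}$$

Put $\mathbb S(I)=C(I;H)\cap L^4(I;\mathcal H^{1/2})$, which embeds in $\mathbb X(I)$. The linear energy estimate gives
$$\|e^{-tA}x+\mathcal Ih\|_{\mathbb S}\le C(\|x\|+\|h\|_{L^2\mathcal H^{-1}}).\tag{2.3}$$
For $0\le\theta<\frac12$ we also have
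$$\|\mathcal Ih\|_{\mathbb S(0,T)}\le CT^{\frac{1-2\theta}4}\|h\|_{L^4\mathcal H^{-1-\theta}},\qquad
\|\mathcal I\Pi_n^\perp h\|_{\mathbb S}\le Cn^{\theta-\frac12}\|h\|_{L^4\mathcal H^{-1-\theta}}.\tag{2.4}$$
These follow from Young's inequality with the kernels $t^{-3/4-\theta/2}\in L^1_{\rm loc}$ and $t^{-(1+\theta)/2}\in L^{4/3}_{\rm loc}$. On the range of $\Pi_n^\perp$ both kernels gain a factor $e^{-n^2t/2}$.

We use throughout that $\|B(x,y)\|_{-1}\le\|x\|_{L^4}\|y\|_{L^4}$ and $\langle B(x,y),y\rangle=0$.

### The Gaussian terms

For $1\le N\le J$ let
$$\Xi_{N,J}=\sup_{0\le t\le1}\|z_J-z_N\|_{\mathcal C\cap\mathcal X\cap\mathcal H^{-1/4}}+\|\mathcal W_J-\mathcal W_N\|_{L^4(0,1;\mathcal H^{-1-2\beta})}.$$
Define $\Xi_J$ in the same way with $z_N$ and $\mathcal W_N$ omitted.

**Lemma 3.** *The limits $z_\infty=z$ and $\mathcal W_\infty=\mathcal W$ exist in these norms, in probability and almost surely along dyadic $J$. For $N\le J\le\infty$ and $L>0$,*
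$$\mathbb P(\Xi_J+N^\delta\Xi_{N,J}>L)\le Ce^{-cL}.$$
*Moreover, $z$ is continuous in $\mathcal H^s$ for every $s<r$.*

*Proof.* Let $J<\infty$ and $\theta=\beta-2\delta$. Let $X$ be $z_J(t)$, or $N^\delta(z_J-z_N)(t)$, or a time increment of either divided by $|t-t'|^{\delta/2}$. Itô's isometry, the bound $\|G^*\phi\|\le C\|\phi\|_\kappa$ and the spectral theorem give
$$\mathbb E\langle X,\phi\rangle^2\le C\|\phi\|^2_{\theta-1},\qquad\phi\in H.\tag{2.5}$$
By the dual of (2.1), also $\mathbb E\langle X,\phi\rangle^2\le C\|\phi\|_{H^{\theta-1}}^2$ for every field $\phi$ on $\mathbb T^2$.

It follows that $\mathbb E|\Delta_jX(x)|^2\le C2^{2j\theta}$. Since $\theta<\beta$, Bernstein's inequality bounds all moments of $\|X\|_{\mathcal C}$. From (2.5) we also get $\mathbb E\|X\|^2_{-1/4}\le C$ and
$$\mathbb E|e^{-\tau A}X(x)|^2+\mathbb E\|e^{-\tau A}X\|_{1/4}^2\le C\tau^{-\frac14-\beta}e^{-c\tau}.$$
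The right side is square integrable in $\tau$, so $\mathbb E\|X\|_{\mathcal X}^4\le C$. Equivalence of Gaussian moments and Kolmogorov's criterion now bound the suprema in time. The same argument with $-r$ in place of $\kappa$ gives continuity in $\mathcal H^s$.

Write two such fields as $X=T_1\mathsf g$ and $X'=T_2\mathsf g$, with $\mathsf g$ standard Gaussian. The operators $\langle\nabla\rangle^{1-\theta}T_i$ are uniformly bounded. For a matrix field $\psi$ we have $\operatorname{Var}\langle X,\psi X'\rangle\le2\|T_1^*\psi T_2\|_{HS}^2$. Therefore
$$\mathbb E\|X\otimes X'-\mathbb E(X\otimes X')\|^2_{H^{-2\beta}}\le C\sum_{k,l\in\mathbb Z^2}\langle l\rangle^{-4\beta}\langle k\rangle^{2\theta-2}\langle l-k\rangle^{2\theta-2}.$$
If $\beta=0$, the sum is finite because $\theta<0$. If $\beta>0$, the sum over $k$ is at most $C\langle l\rangle^{4\theta-2}$, and the total is finite because $\theta<\beta$. By (2.1) with $s=1+2\beta$, this bounds $\mathcal W_J$ and $N^\delta(\mathcal W_J-\mathcal W_N)$ in $L^2(\Omega;\mathcal H^{-1-2\beta})$ at each time.

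Hypercontractivity for Banach-valued Gaussian polynomials of degree at most two gives the $L^4$ bounds in time and the exponential tails. The limits then exist by completeness and Borel–Cantelli. ∎

### Local solutions

**Lemma 4.** *Let $\Pi$ be the identity or some $\Pi_J$. Let $\ell,a,a'\in\mathbb X(0,T)$ and $\sup_{[0,T]}\|\zeta\|_{\mathcal C}\le Z$.*

*(i) There is $\varepsilon_0>0$ with the following property. If $T\le1$, $|\chi(t)|\le1$ and $\|\ell\|_{\mathbb X}+\|a\|_{\mathbb X}+T^{1/8}Z\le\varepsilon_0$, then*
$$d=\ell-\mathcal I\Pi[\chi B(d)+\mathcal B(a+\zeta,d)]$$
*has a solution with $\|d\|_{\mathbb X}\le2\|\ell\|_{\mathbb X}$.*

*(ii) For any $T$, if $d\in\mathbb X(0,T)$ solves $d=\ell-\mathcal I\Pi[B(a,d)+B(d,a')+\mathcal B(\zeta,d)]$, then*
$$\|d-\ell\|_{\mathbb S}\le e^{Cm}\|\ell\|_{\mathbb X},\qquad m=1+\|a\|_{\mathbb X}^4+\|a'\|_{\mathbb X}^4+T(1+Z)^8.$$

*Proof.* Part (i) is the contraction principle, using (2.2)–(2.4).

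For (ii), split $[0,T]$ into at most $Cm$ intervals $I$ on which $\|a\|_{\mathbb X(I)}+\|a'\|_{\mathbb X(I)}+|I|^{1/8}(1+Z)$ is small. On each of them the same estimates give
$$\|d-\ell\|_{\mathbb S(I)}\le C\|(d-\ell)(\inf I)\|+C\|\ell\|_{\mathbb X}.$$
Iterating proves the claim. ∎

Part (i) gives local existence for (1.2), and part (ii) gives uniqueness. If the maximal time $T^*$ is finite, then $\|v\|_{\mathbb X(0,T^*)}=\infty$. Otherwise $v$ would have a limit in $H$ at $T^*$ and could be continued.

Take $J$ dyadic and $x_J\in\Pi_JH$ with $x_J\to x$ in $\mathcal X$. The Galerkin equation
$$du^J+(Au^J+\Pi_JB(u^J))\,dt=\Pi_J(f+\mathfrak c_J)\,dt+\Pi_JG\,dW,\qquad u^J(0)=x_J,\tag{2.6}$$
is globally well posed by the energy estimate. The process $v^J=u^J-z_J$ solves
$$\partial_tv^J+Av^J+\Pi_J[B(v^J)+\mathcal B(z_J,v^J)+\mathcal W_J-f]=0.\tag{2.7}$$
For $T<T^*$, the difference $d=v^J-v$ satisfies the equation of Lemma 4(ii) with $a=v^J$, $a'=v$, $\zeta=z_J$ and
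$$\ell=e^{-tA}d(0)+\mathcal I\Pi_J^\perp({:}B(u){:}-f)-\mathcal I\Pi_J[\mathcal B(z_J-z,v)+\mathcal W_J-\mathcal W].$$
This $\ell$ tends to zero in $\mathbb X(0,T)$. Apply the lemma up to the first time at which $\|d\|_{\mathbb X(0,t)}=1$. We conclude that, almost surely,
$$v^J\to v\ \text{ in }\mathbb X(0,T)\text{ and in }C_{\rm loc}((0,T];H),\qquad u^J\to u\ \text{ in }C([0,T];\mathcal X).\tag{2.8}$$
The same argument gives continuous dependence on $x\in\mathcal X$.

## 3. A regularity criterion

A weak space-time norm controls the norm of $\mathbb S$, with polynomial loss.

**Lemma 5.** *Let $I=[t_0,t_1]$ have length at most $2$. Let $v$ and $\ell$ take values in $\Pi_JH$, with $\|\ell\|_{\mathbb X(I)}\le2$ and*
$$\partial_tv+Av+\Pi_J[B(v+\ell)+\mathcal B(\zeta,v)-h]=0.$$
*Suppose that $\Lambda\ge2$ bounds $\sup_I\|\zeta\|_{\mathcal C}$, $\|h\|_{L^4(I;\mathcal H^{-1-2\beta})}$ and $\|v\|_{L^2(I;\mathcal H^{-1/4})}$. Then*
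$$\|v\|_{\mathbb S(I)}\le C\|v(t_0)\|+\Lambda^p.$$

*Proof.* Take $t_0=0$ and put $R=\|v\|_{\mathbb S(I)}$. Interpolation gives
$$\|v\|_{L^2H}\le C\Lambda R^{1/3},\qquad \|v\|_{L^2\mathcal H^\beta}+\|v\|_{L^4H}\le C\Lambda R^{2/3}.\tag{3.1}$$
We may assume $R\ge\Lambda^p$, with $p$ large. Put $n=R^{8/3}$, $n'=R^2$, $\varepsilon=(1-4\beta)/3$, and
$$y=\mathcal I\Pi_J[\Pi_{n'}^\perp h-\Pi_n^\perp\mathcal B(\zeta,v)],\qquad g=\Pi_{n'}h-\Pi_n\mathcal B(\zeta,v).$$
By (2.2),
$$\|\Pi_n^\perp\mathcal B(\zeta,v)\|_{-1-\beta}\le C\Lambda(\|v\|+n^{-\beta}\|v\|_\beta),\qquad\|\Pi_n\mathcal B(\zeta,v)\|_{-1}\le C\Lambda(n^\beta\|v\|+\|v\|_\beta).$$
Together with (2.4) and (3.1), this yields
$$\|y\|_{\mathbb S}\le C\Lambda^2\big(n'^{\,2\beta-\frac12}+n^{\beta-\frac12}R^{2/3}+n^{-\frac12}R\big)\le C\Lambda^2R^{-\varepsilon}\le1,$$
$$\|g\|_{L^2\mathcal H^{-1}}\le C\Lambda^2\big(n'^{\,2\beta}+n^\beta R^{1/3}+R^{2/3}\big)\le C\Lambda^2R^{1-\varepsilon}.$$

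Let $w=v-y$ and $q=y+\ell$. Then $\partial_tw+Aw+\Pi_J[B(w+q)-g]=0$. Testing with $w$ and using $\|w\|_{L^4}^2\le C\|w\|\|w\|_1$ gives
$$\frac d{dt}\|w\|^2+\|w\|_1^2\le C\|q\|_{L^4}^4(1+\|w\|^2)+C\|g\|_{-1}^2.$$
Since $\|q\|_{L^4L^4}\le C$, Gronwall's lemma gives $R\le C\|v(0)\|+C\Lambda^2R^{1-\varepsilon}$. For large $p$ the last term is at most $R/2$. ∎

## 4. The entropy estimate

For a symmetric operator $K$ on $\Pi_JH$, write $B[K]=\sum_{j,k}\langle Ke_j,e_k\rangle B(e_j,e_k)$. Thus $\mathbb EB(X)=B(\mathbb EX)+B[\operatorname{Cov}X]$. If $K\ge0$, diagonalising $K$ gives
$$\|B[K]\|_{-1}\le C\operatorname{Tr}(A^{1/2}K).\tag{4.1}$$
We need a refinement in the spirit of the Brezis–Gallouët inequality.

**Lemma 6.** *If $K=K_1-K_2$ with $K_1,K_2\ge0$, and $M\ge2$, then*
$$\|B[K]\|_{-1}\le C\sqrt{\log M}\,\|A^{1/2}K\|_{HS}+CM^{-1}\operatorname{Tr}\big(A^{1/2}(K_1+K_2)\big).$$

*Proof.* Let $K(x,x')$ be the integral kernel of $K$. Its $H^1(\mathbb T^2\times\mathbb T^2)$ norm is at most $C\|A^{1/2}K\|_{HS}$, and $\|B[K]\|_{-1}\le\|K(x,x)\|_{L^2}$. The $l$-th Fourier coefficient of $K(x,x)$ is $\sum_k\hat K(k,l-k)$.

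The terms with $|k|\le M\langle l\rangle$ give the first part of the bound, by Cauchy–Schwarz and
$$\sum_{|k|\le M\langle l\rangle}\big(\langle k\rangle^2+\langle l-k\rangle^2\big)^{-1}\le C\log M.$$

For the other terms, diagonalise $K_1$ and $K_2$. A kernel $\phi\otimes\phi$ contributes at most $\sum_{|k|>M\langle l\rangle/2}|\hat\phi(k)|^2$. By Minkowski's inequality, the $\ell^2$ norm in $l$ of this expression is at most
$$\sum_k|\hat\phi(k)|^2\,\#\{l:\langle l\rangle<2|k|/M\}^{1/2}\le CM^{-1}\|\phi\|_{1/2}^2.$$
Summing over the eigenvectors completes the proof. ∎

**Proposition 7.** *Let $2\le N\le J<\infty$ and $M\ge N$. Let $v_0\in\Pi_JH$ be $\mathcal F_0$-measurable, with $\|v_0\|\le R_0$ for a constant $R_0\le M$. Let $g$ be progressively measurable, with $\int_0^\infty\|g\|_{-1}^2dt\le1$. Let $U$ solve*
$$dU+(AU+\Pi_JB(U))\,dt=\Pi_J(f+\mathfrak c_N+g)\,dt+\Pi_NG\,dW,\qquad U(0)=z_N(0)+v_0.$$
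*Then for every $t_0\in[0,M]$,*
$$\mathbb P\Big(\int_{t_0}^{t_0+1}\|U\|_{-1/4}^2\,dt>C\big(e^{-ct_0}R_0^2+(\log M)^{32}\big)\Big)\le\frac1M.$$

*Proof.* Put $Q=\Pi_NGG^*\Pi_N$, and let $\Sigma=\int_0^\infty e^{-tA}Qe^{-tA}dt$ be the covariance of $z_N$. Then $\mathfrak c_N=B[\Sigma]$. Since $\langle Qe_k,e_k\rangle\le C\lambda_k^\kappa$ and $\kappa<\frac14$,
$$\operatorname{Tr}Q\le CM^3,\qquad\operatorname{Tr}(A^{1/2}\Sigma)\le CM^2,\qquad\operatorname{Tr}(A^{-1/4}\Sigma)\le C.\tag{4.2}$$

**Step 1: conditioning.** Let $\mathcal E$ be any event with $\mathbb P(\mathcal E)\ge1/M$. Write $\mathbf E$ for expectation under $\mathbb Q=\mathbb P(\cdot\,|\,\mathcal E)$. It suffices to prove
$$\mathbf E\int_{t_0}^{t_0+1}\|U\|^2_{-1/4}\,dt\le C\big(e^{-ct_0}R_0^2+(\log M)^{32}\big),\tag{4.3}$$
because the event in the statement then cannot have probability $1/M$ or more.

The relative entropy of $\mathbb Q$ with respect to $\mathbb P$ is at most $\log M$. By Girsanov's theorem under finite entropy [Fö, Lé], there is an adapted process $h$ with $\mathbf E\int_0^\infty\|h\|^2dt\le2\log M$ such that $W-\int_0^\cdot h\,dt$ is a $\mathbb Q$-Wiener process. Under $\mathbb Q$, therefore, $U$ solves the same equation with $f+g$ replaced by
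$$F=f+g+\Pi_NGh.$$

Under $\mathbb P$, the ordinary energy identity, (4.1), (4.2) and the Burkholder–Davis–Gundy inequality show that
$$\sup_{t\le M+1}\|U\|^2+\int_0^{M+1}\|U\|_1^2\,dt$$
has all moments, and that its second moment is at most $CM^{10}$. Since $\mathbb Q\le M\mathbb P$, the function $\epsilon(t)=M^{-12}\,\mathbf E(\|U\|_1^2+\|U\|_{1/2}^4)$ satisfies
$$\int_0^{M+1}\epsilon(t)\,dt\le C.\tag{4.4}$$

**Step 2: the functional.** Let $s_*>1$ be a parameter, to be fixed in Step 6. Until then, constants do not depend on it. For $\alpha\ge1$ put
$$\Gamma=\int_0^\infty e^{-2\alpha t}e^{-tA}Qe^{-tA}dt,\qquad\text{so that}\qquad A\Gamma+\Gamma A=Q-2\alpha\Gamma.$$
Since $A^{-1/8}G$ is bounded,
$$\|A^{5/8}\Gamma\|\le C\int_0^\infty e^{-2\alpha t}t^{-7/8}dt\le C\alpha^{-1/8}.$$
Take $\alpha=Cs_*^8$ with $C$ large. Point evaluations are bounded on $\mathcal H^{5/4}$, so for $1\le s\le s_*$,
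$$s\|\Gamma\|\le\tfrac12,\qquad s\|A^{1/2}\Gamma\|\le C,\qquad s^2\sup_x\sum_k|\Gamma e_k(x)|^2\le C.\tag{4.5}$$
The operator $\Sigma'=\Sigma-\Gamma$ is nonnegative, and $\langle\Sigma'e_k,e_k\rangle\le C\alpha\lambda_k^{\kappa-2}$. Hence
$$\operatorname{Tr}\Sigma'+\|B[\Sigma']\|_{-1}\le C\operatorname{Tr}(A^{1/2}\Sigma')\le C\alpha.\tag{4.6}$$

We now work in the Euclidean space $\Pi_JH$, and for the rest of this proof $\nabla$ and $\Delta$ act on its variable $y$. For $s\in[1,s_*]$, let $\xi$ be an independent centred Gaussian vector with covariance $S=s^{-1}-\Gamma\ge(2s)^{-1}$. Let $\pi=\pi_{t,s}$ be the density of
$$Y=U(t)+\xi$$
under $\mathbb Q$. Let $\gamma_s$ be the centred Gaussian density with covariance $s^{-1}$. Define
$$\Phi=\frac1s\int\pi\log\frac\pi{\gamma_s},\qquad a=\frac1s\nabla\log\frac\pi{\gamma_s},\qquad K=\frac1s\nabla a,\qquad\eta=-\nabla\log\pi.$$
Then $a=y-\eta/s$, and $K$ is symmetric. Inside expectations, these functions are evaluated at $Y$. Put
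$$\mathcal D=\mathbf E\|a\|_1^2,\qquad\mathcal D'=\partial_s\mathcal D.$$

The differentiations and integrations by parts below are justified as follows. Since $U$ has all moments, $\pi$ is a Schwartz function and $\pi(y)\ge\exp(-C'(1+\|y\|^2))$, locally uniformly in $(t,s)$. The derivatives of $\log\pi$ are polynomials in the conditional moments of $\xi$ given $Y=y$. These grow at most polynomially, by Jensen's inequality and the identity
$$\mathbf E\big[\exp(\tfrac12\langle S^{-1}\xi,\xi\rangle)\,\big|\,Y=y\big]=\text{const}/\pi(y).$$
Finally, the drift of $U$ is square integrable in $(t,\omega)$. By Itô's formula, $\pi$ is absolutely continuous in $t$, and $\partial_t\pi$ decays faster than any power of $\|y\|$, with bounds that are integrable in time.

**Step 3: identities.** Put $\Theta=sS=1-s\Gamma$. Differentiating the Gaussian convolution gives $\mathbf E[\xi|Y]=S\eta$ and $\operatorname{Cov}(U|Y)=S+S(\nabla^2\log\pi)S$. Since $\nabla^2\log\pi=s^2K-s$, we obtain
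$$\mathbf E[U|Y]=a+\Gamma\eta,\qquad\operatorname{Cov}(U|Y)=\Gamma-s\Gamma^2+\Theta K\Theta.\tag{4.7}$$
Integration by parts reads
$$\mathbf E[\eta_k\varphi(Y)]=\mathbf E[\partial_k\varphi(Y)].\tag{4.8}$$

In the variable $T=1/s$ we have $\partial_T\pi=\frac12\Delta\pi$. Hence $a=y+T\nabla\log\pi$ satisfies
$$\partial_Ta=\tfrac12\Delta a+(\nabla\log\pi\cdot\nabla)a.$$
It follows that
$$\partial_T\int a_k^2\,\pi=\int\big(a_k\Delta a_k-\tfrac12\Delta(a_k^2)\big)\pi=-\int|\nabla a_k|^2\pi.$$
Multiply by $\lambda_k$, sum over $k$, and use $\partial_s=-T^2\partial_T$. This gives the key identity
$$\mathcal D'=\mathbf E\|A^{1/2}K\|_{HS}^2.\tag{4.9}$$

Next, Itô's formula gives
$$\partial_t\Phi=\mathbf E\langle-AU-B(U)+B[\Sigma]+F,\,a\rangle+\tfrac s2\,\mathbf E\operatorname{Tr}(QK).$$
By (4.7), (4.8) and the symmetry of $K$,
$$\mathbf E\langle AU,a\rangle=\mathcal D+s\,\mathbf E\operatorname{Tr}(\Gamma AK)=\mathcal D+\tfrac s2\,\mathbf E\operatorname{Tr}\big((Q-2\alpha\Gamma)K\big).$$
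By (4.7) and the cancellation $\langle B(\cdot,a),a\rangle=0$,
$$\mathbf E\langle B(U),a\rangle=\mathbf E\big\langle B(a,\Gamma\eta)+B(\Gamma\eta)+B[\Gamma-s\Gamma^2+\Theta K\Theta],\,a\big\rangle.$$
Combining the last three formulas,
$$\begin{aligned}\partial_t\Phi+\mathcal D={}&\alpha s\,\mathbf E\operatorname{Tr}(\Gamma K)-\mathbf E\langle B(a,\Gamma\eta),a\rangle\\&+\mathbf E\big\langle F+B[\Sigma']+sB[\Gamma^2]-B(\Gamma\eta)-B[\Theta K\Theta],\,a\big\rangle.\end{aligned}\tag{4.10}$$

**Step 4: estimates.** By (4.5), $s\|\Gamma\|_{HS}\le C$. So the first term on the right of (4.10) is at most $C\alpha\sqrt{\mathcal D'}$.

For the second term, (4.8) gives
$$\mathbf E\langle B(a,\Gamma\eta),a\rangle=s\sum_k\mathbf E\big[\langle B(Ke_k,\Gamma e_k),a\rangle+\langle B(a,\Gamma e_k),Ke_k\rangle\big].$$
Apply Cauchy–Schwarz in $k$ under the spatial integral, and use (4.5). The modulus of this expression is at most
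$$C\,\mathbf E\big[\|K\|_{HS}\|a\|_1+\|a\|\,\|A^{1/2}K\|_{HS}\big]\le C\sqrt{\mathcal D\mathcal D'}.$$

We turn to the second line of (4.10). By (4.5), $\|sB[\Gamma^2]\|_{-1}\le C$. The vector $\Gamma\eta=\mathbf E[\Gamma S^{-1}\xi\,|\,Y]$ is a conditional expectation of a Gaussian vector with covariance at most $2s\Gamma^2$. Jensen's inequality, (4.5) and $\operatorname{rank}\Gamma\le CN^2$ therefore give
$$\mathbf E\|B(\Gamma\eta)\|_{-1}^2\le\mathbf E\|\Gamma\eta\|_{L^4}^4\le C,\qquad\mathbf E\|\Gamma\eta\|_1^2\le CM^2.\tag{4.11}$$

By (4.5) again, $\|A^{1/2}\Theta K\Theta\|_{HS}\le C\|A^{1/2}K\|_{HS}$. By (4.7), $\Theta K\Theta$ is the difference of the nonnegative operators $\operatorname{Cov}(U|Y)$ and $\Gamma-s\Gamma^2\le\Sigma$. Moreover $\operatorname{Tr}(A^{1/2}\operatorname{Cov}(U|Y))\le\mathbf E[\|U\|_{1/2}^2|Y]$. Lemma 6, with $M^6$ in place of $M$, thus yields
$$\mathbf E\|B[\Theta K\Theta]\|_{-1}^2\le C(\log M)\,\mathcal D'+C(1+\epsilon(t)).$$

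Put $\mathcal R(t)=\alpha^2+\mathbf E\|F\|_{-1}^2+\epsilon(t)$. These bounds, (4.6) and Young's inequality turn (4.10) into
$$\partial_t\Phi+\tfrac12\mathcal D\le C(\log M)\,\mathcal D'+C\mathcal R.$$

The Gaussian logarithmic Sobolev inequality gives $\Phi\le\frac12\mathbf E\|a\|^2\le C\mathcal D$. By (4.7), (4.2) and (4.11),
$$\begin{aligned}\mathbf E\|U\|^2_{-1/4}&\le\mathbf E\|a+\Gamma\eta\|^2_{-1/4}+\operatorname{Tr}(A^{-1/4}\Sigma)+\|A^{-3/4}\|_{HS}\,\mathbf E\|A^{1/2}\Theta K\Theta\|_{HS}\\&\le C(1+\mathcal D+\mathcal D').\end{aligned}$$
Hence there is $C_0\ge1$, independent of $s_*$, such that with $s_0=C_0\log M$,
$$\partial_t\Phi+c\,\Phi+c\,\mathbf E\|U\|_{-1/4}^2\le\tfrac14(s_0\mathcal D'-\mathcal D)+C\mathcal R.\tag{4.12}$$

**Step 5: the initial value.** Let $q$ be the density of $z_N(0)+\xi$ under $\mathbb P$. It is centred Gaussian with covariance $s^{-1}+\Sigma'$. Compare the law of $(\omega,Y)$ under $\mathbb Q$ with that of $(\omega,z_N(0)+\xi)$ under $\mathbb P$. The chain rule and the monotonicity of relative entropy give, at $t=0$,
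$$\int\pi\log\frac\pi q\le\log M+\tfrac12\mathbf E\langle S^{-1}v_0,v_0\rangle\le\log M+sR_0^2.$$

Also $\log(q/\gamma_s)(y)\le\frac12\langle\Upsilon y,y\rangle$, where $\Upsilon=s-(s^{-1}+\Sigma')^{-1}$ satisfies $0\le\Upsilon\le s$. Therefore
$$\int\pi\log\frac q{\gamma_s}\le sR_0^2+\mathbf EX,\qquad X=\|\Upsilon^{1/2}(z_N(0)+\xi)\|^2.$$
Under $\mathbb P$, $X$ is a nonnegative Gaussian quadratic form with mean $s\operatorname{Tr}\Sigma'\le Cs\alpha$. Thus $\mathbb E\exp(cX/(s\alpha))\le2$, and Jensen's inequality gives $\mathbf EX\le Cs\alpha\log M$. Altogether,
$$\Phi(0,s)\le2R_0^2+C\alpha\log M.\tag{4.13}$$

**Step 6: averaging over $s$.** Choose $s_*=1+12s_0\log M$. Then $\alpha\le C(\log M)^{16}$. The weight $w(s)=s_0^{-1}e^{-(s-1)/s_0}$ has mass between $\frac12$ and $1$ on $[1,s_*]$, and
$$\int_1^{s_*}(s_0\mathcal D'-\mathcal D)\,w\,ds=\big[s_0w\mathcal D\big]_1^{s_*}\le M^{-12}\mathcal D(t,s_*)\le C(1+\epsilon(t)).$$
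The last inequality uses $\mathcal D\le2\mathbf E\|U\|_1^2+CM^2$, which follows from (4.7) and (4.11).

By (4.12), the nonnegative function $\bar\Phi(t)=\int_1^{s_*}\Phi\,w\,ds$ satisfies
$$\bar\Phi'+c\,\bar\Phi+c\,\mathbf E\|U\|^2_{-1/4}\le C\mathcal R.$$
Multiply by $e^{ct}$ and integrate over $[0,t_0+1]$. Using (4.4), (4.13) and $\mathbf E\int\|F-f\|_{-1}^2dt\le C\log M$, we obtain (4.3). ∎

## 5. Global bounds and invariant measures

**Lemma 8.** *Let $L$ be a sufficiently large integer and $J\ge\exp(L^{10})$. Let $v$ solve (2.7), with $v(0)$ $\mathcal F_0$-measurable and $\|v(0)\|\le R_0\le e^{2L}$. With probability at least $1-Ce^{-cL}$,*
$$\|v\|_{\mathbb S(k,k+1)}\le L^p(1+e^{-ck}R_0^p),\qquad k=0,\dots,L-1.$$

*Proof.* Put $N=M=\exp(L^{10})$. Define $y$ by $y(0)=0$ and
$$\partial_ty+Ay+\Pi_J\mathcal B(z_N,y)=-\Pi_J[\mathcal B(z_J-z_N,v)+\mathcal W_J-\mathcal W_N].$$
Subtracting this from (2.7) shows that $z_N+v-y$ solves the equation of Proposition 7 with force $B(v-y)-B(v)$. Let $g$ be this force, switched off at the first time $\vartheta$ at which its $L^2(0,t;\mathcal H^{-1})$ norm reaches $1$. Let $U$ be the corresponding solution. Then $U=z_N+v-y$ on $[0,\vartheta]$.

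By Lemma 3, stationarity and Proposition 7, the following hold on all the intervals $[k,k+1]\subset[0,L]$, with probability at least $1-Ce^{-cL}$:
$$\Xi_N,\ \Xi_J,\ N^\delta\Xi_{N,J}\le L,\qquad\|U\|_{L^2(k,k+1;\mathcal H^{-1/4})}\le C(L^{160}+e^{-ck}R_0).$$
We argue on this event.

Let $t_1$ be the largest $t\le L$ with $\|v\|_{\mathbb S(0,t)}\le e^{L^2}$. By Lemma 4(ii), (2.2) and (2.4),
$$\|y\|_{\mathbb S(0,t_1)}\le e^{CL^9}N^{-\delta}e^{L^2}\le e^{-2L^2}.$$
So $\|B(v-y)-B(v)\|_{L^2(0,t_1;\mathcal H^{-1})}\le Ce^{-L^2}<1$, and hence $\vartheta>t_1$.

Let $I_k=[k,k+1]\cap[0,t_1]$ and $\mathsf R_k=\|v\|_{\mathbb S(I_k)}$. Since $v=U-z_N+y$ on $[0,t_1]$,
$$\|v\|_{L^2(I_{k-1}\cup I_k;\mathcal H^{-1/4})}\le\Lambda_k:=C(L^{160}+e^{-ck}R_0).$$
Lemma 5, with $\ell=0$ and $h=f-\mathcal W_J$, gives $\mathsf R_0\le C\Lambda_0^p$. For $1\le k\le t_1$, (3.1) provides $t_0\in I_{k-1}$ with $\|v(t_0)\|\le C\Lambda_k\mathsf R_{k-1}^{1/3}$. Applying Lemma 5 from $t_0$ gives
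$$\mathsf R_k\le C\Lambda_k\mathsf R_{k-1}^{1/3}+\Lambda_k^p\le\tfrac12\mathsf R_{k-1}+C\Lambda_k^p.$$
This recursion yields the asserted bound on each $I_k$. In particular $\|v\|_{\mathbb S(0,t_1)}\le e^{CL}<e^{L^2}$, so $t_1=L$ by continuity. ∎

**Proposition 9.** *Let $x\in\mathcal X$ and $L\ge C+\log V(x)$. With probability at least $1-Ce^{-cL}$, we have $T^*>L$ and*
$$\|v\|_{\mathbb X(0,1)}\le(LV(x))^p,\qquad V(u(t))\le L^p\big(1+e^{-ct}V(x)^p\big)\quad\text{for }1\le t\le L.$$

*Proof.* We may take $L$ to be an integer. Write $x=x_1+x_2$ with $\|x_1\|\le V(x)$ and $\|x_2\|_{\mathcal X}<1$. Choose $x_J=\Pi_Jx_1+x_{2,J}$, where $x_{2,J}\in\Pi_JH$, $\|x_{2,J}\|_{\mathcal X}<1$ and $x_{2,J}\to x_2$. Put $n=(2L)^{1/\delta}$, let $J$ be large, and set
$$\ell(t)=e^{-tA}\big(x_{2,J}-(z_J-z_n)(0)\big),\qquad\tilde v=v^J-\ell.$$

With probability at least $1-Ce^{-cL}$ we have $\Xi_n,\Xi_J\le L$ and $\Xi_{n,J}\le\frac12$. On this event, $\|\ell\|_{\mathbb X(0,\infty)}\le2$ and $\|\tilde v(0)\|\le V(x)+n^{1/4}L$. The function $\tilde v$ solves the equation of Lemma 5 with $h=f-\mathcal W_J-\mathcal B(z_J,\ell)$, whose norm on $[0,1]$ is at most $CL$. Hence
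$$\|\tilde v\|_{\mathbb S(0,t)}\le R:=CV(x)+L^p$$
as long as $t\le1$ and $\|\tilde v\|_{L^2(0,t;\mathcal H^{-1/4})}\le1$. The latter norm is then at most $Ct^{1/2}R$. By continuity, the bound holds up to the deterministic time $\tau=cR^{-2}$.

Since $\|\ell(t)\|$ is decreasing, $\|\ell(\tau)\|\le C\tau^{-1/4}$. Thus $\|v^J(\tau)\|\le CR\le e^{2L}$. Apply Lemma 8 from time $\tau$, replacing $v^J(\tau)$ by $0$ where this bound fails. With probability at least $1-Ce^{-cL}$,
$$\|v^J\|_{\mathbb X(0,L)}\le(LV(x))^p,\qquad\|v^J(t)\|\le L^p(1+e^{-ct}V(x)^p)\quad\text{for }1\le t\le L.$$

With at least the same probability, these bounds hold for infinitely many $J$. By (2.8) and the blow-up criterion, $T^*>L$ on that event and $v$ satisfies the same bounds.

Finally, Lemma 3 gives $\|z-z_n\|_{\mathcal X}\le\frac12$ and $\|z_n\|\le n^{1/4}L$ on $[0,L]$, with probability at least $1-Ce^{-cL}$. In that case $V(u(t))\le2+n^{1/4}L+\|v(t)\|$. ∎

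### Proof of Theorem 1(a)

Letting $L\to\infty$ gives $T^*=\infty$ almost surely. Continuous dependence on $x$ gives the Feller property.

Let $P^J_t$ be the semigroup of (2.6), and let $\varphi\in C_b(\mathcal X)$. By (2.8), $P^J_t\varphi(x_J)\to P_t\varphi(x)$ whenever $x_J\to x$. We may therefore pass to the limit in
$$\mathbb E[\varphi(u^J(t+t'))\,|\,\mathcal F_{t'}]=P_t^J\varphi(u^J(t')),$$
which gives the Markov property. ∎

### Proof of Theorem 1(b)

We know that $u-z-e^{-tA}(x-z(0))\in C([0,\infty);H)$. This settles the case $s\le0$.

Now let $r>0$. Then $\beta=0$, $z$ is continuous in $L^\infty$, and ${:}B(u){:}=B(u)-\bar{\mathfrak c}$. Suppose that $v(0)\in\mathcal H^s$ for some $s\in(0,1)$, and choose $q\in(4,\infty)$ with $1-2s<4/q<1-s$. Then $e^{-tA}v(0)\in L^q\mathcal H^{1/2}$. The Hardy–Littlewood–Sobolev inequality for the kernel $t^{-3/4}$ gives
$$\|\mathcal IB(u,d)\|_{L^q\mathcal H^{1/2}}\le C\|u\|_{L^4L^4}\|d\|_{L^qL^4}.$$

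On an interval where $\|u\|_{L^4L^4}$ is small, the map
$$d\mapsto e^{-tA}v(0)+\mathcal I\big(f+\bar{\mathfrak c}-B(u,z+d)\big)$$
is therefore a contraction on both $L^q\mathcal H^{1/2}$ and $L^4\mathcal H^{1/2}$. Its fixed point $v$ lies in $L^q\mathcal H^{1/2}$, so $B(u)\in L^{q/2}\mathcal H^{-1}$. Since $\frac{1+s}2<1-\frac2q$, Duhamel's formula shows that $v$ is continuous in $\mathcal H^s$. Finitely many such intervals cover any $[0,T]$.

For general $x$, we have $v(t_0)\in\mathcal H^{1/2}$ for almost every $t_0>0$. By the above, $B(u)$ is locally bounded in $\mathcal H^{-1}$ on $[t_0,\infty)$. Thus $v\in C((t_0,\infty);\mathcal H^s)$ for all $s<1$. Adding $z$ and using Lemma 3 proves (b). ∎

### Proof of Theorem 1(c)

Fix $p$ as in Proposition 9 and let $E_L=\{V>L^{p+1}\}$. For large $L$, that proposition gives $P_L(x,E_L)\le Ce^{-cL}$ whenever $x\notin E_{2L}$. So every probability measure $\nu$ satisfies
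$$(\nu P_L)(E_L)\le Ce^{-cL}+\nu(E_{2L}).\tag{5.1}$$
If $\mu$ is invariant, iterating (5.1) gives $\mu(E_L)\le Ce^{-cL}$. This is the tail bound. Part (b) gives $\mu(\mathcal H^s)=1$.

We now prove existence. Proposition 9 gives $P_t(0,E_L)\le Ce^{-cL}$ for $1\le t\le2L$. Iterating (5.1) finitely many times extends this to all $t\ge1$.

Moreover, for all $R,\varepsilon>0$ there is a compact set $\mathcal K\subset\mathcal X$ such that
$$\int_0^1P_t(x,\mathcal K^c)\,dt\le\varepsilon\qquad\text{whenever }V(x)\le R.\tag{5.2}$$
Indeed, $z(t)$ has a fixed law on $\mathcal X$, the norm $\|v\|_{L^4(0,1;\mathcal H^{1/4})}$ is bounded in probability uniformly in such $x$, and $\mathcal H^{1/4}$ embeds compactly in $\mathcal X$.

These two facts show that the time averages of $P_t(0,\cdot)$ are tight. The Krylov–Bogoliubov theorem gives an invariant measure. ∎

## 6. Exponential mixing

Assume (ND). Then $\mathcal H^{1-\beta}\subset\operatorname{Ran}G$, and by the closed graph theorem $G$ has a bounded right inverse $G^{-1}:\mathcal H^{1-\beta}\to H$. Write
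$$\mathsf d_t(x,x')=\sup_E|P_t(x,E)-P_t(x',E)|.$$

**Lemma 10.** *For $t>0$, the measures $P_t(x,\cdot)$, $x\in\mathcal X$, are mutually equivalent and depend continuously on $x$ in total variation.*

*Proof.* Fix $x,x'\in\mathcal X$ and $\varepsilon>0$, and take approximations $x_J\to x$ and $x_J'\to x'$. For $\tau\le\min(t,1)$, let $\chi$ equal $1$ on $[0,\tau/2]$, vanish after $\tau$, and be affine in between. Let $d$ solve the finite-dimensional equation
$$\partial_td+Ad+\Pi_J[\mathcal B(u^J,d)+\chi B(d)]=0,\qquad d(0)=x_J'-x_J.$$
Then $u^J+\chi d$ starts at $x_J'$ and equals $u^J$ after time $\tau$. It solves (2.6) with $dW$ replaced by $dW+h\,dt$, where $h=\chi'G^{-1}d$ is adapted.

By (2.8), we can choose $\tau$ so that, for all large $J$, the event
$$\|e^{-\cdot A}d(0)\|_{\mathbb X(0,\tau)}+\|v^J\|_{\mathbb X(0,\tau)}+\tau^{1/8}\sup_{[0,1]}\|z_J\|_{\mathcal C}\le\varepsilon_0$$
has probability at least $1-\varepsilon$. One value of $\tau$ works for all $x'$ with $\|x'-x\|_{\mathcal X}\le\varepsilon_0/4$.

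On this event, Lemma 4(i) gives $\|d\|_{\mathbb X(0,\tau)}\le2\min(\varepsilon_0,\|d(0)\|_{\mathcal X})$. Since $\mathcal I$ maps $L^2\mathcal H^{-1-\beta}$ into $L^2\mathcal H^{1-\beta}$, and $\chi'$ vanishes on $[0,\tau/2)$, we get
$$\int_0^\tau\|h\|^2dt\le\mathsf k_J:=C_\tau\|x_J'-x_J\|_{\mathcal X}^2.$$

Switch $h$ off when its squared $L^2$ norm reaches $\mathsf k_J$, and let $\hat u$ be the resulting controlled solution from $x_J'$. Then $\mathbb P(\hat u(t)\ne u^J(t))\le\varepsilon$. The Girsanov density $\mathsf Z$ that removes $h$ satisfies $\mathbb E\mathsf Z^2\le e^{\mathsf k_J}$ and $\mathbb E\mathsf Z^{-1}\le e^{\mathsf k_J}$.

Let $\varphi:\mathcal X\to[0,1]$ be continuous. Apply Cauchy–Schwarz and let $J\to\infty$. With $\mathsf k=C_\tau\|x'-x\|_{\mathcal X}^2$, we find
$$P_t\varphi(x)\le\varepsilon+\big(e^{\mathsf k}P_t\varphi(x')\big)^{1/2},\qquad|P_t\varphi(x)-P_t\varphi(x')|\le\varepsilon+(e^{\mathsf k}-1)^{1/2}.$$
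Both inequalities extend to Borel $\varphi$ by approximation. Since $\varepsilon$ is arbitrary, the first gives $P_t(x,\cdot)\ll P_t(x',\cdot)$ and the second gives continuity. ∎

### Proof of Theorem 1(d)

Lemma 10 and the identity $\mu=\mu P_t$ give the equivalence statement. For the rate, we adapt the proof of Harris' theorem in [HM]. Write $R=V(x)+V(x')$.

*Large $R$.* Take $t_0=C_1\log R$ with $C_1$ large. Integrating the tail bound of Proposition 9 gives
$$P_{t_0}V(x)+P_{t_0}V(x')\le C(\log R)^p\le\sqrt R$$
for all $R\ge R_1$, where $R_1$ is a sufficiently large constant.

*Bounded $R$.* Let $R<R_1$, and take $\mathcal K$ from (5.2) for the parameters $R_1$ and $\frac14$. There is $t\le1$ with $P_t(x,\mathcal K^c)+P_t(x',\mathcal K^c)\le\frac12$. By Lemma 10 and compactness, $\mathsf d_1\le1-2\eta_0$ on $\mathcal K\times\mathcal K$ for some $\eta_0>0$. Hence
$$\mathsf d_2(x,x')\le\mathsf d_{t+1}(x,x')\le1-\eta_0.$$
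Proposition 9 also gives $P_2V(x)+P_2V(x')\le C_2$. In this case we take $t_0=2$.

*Contraction.* Let $b=\eta_0/(2C_2)$ and $\varpi(x,x')=1+b(V(x)+V(x'))$. Let $(X,X')$ be a maximal coupling of $P_{t_0}(x,\cdot)$ and $P_{t_0}(x',\cdot)$. Then $\mathbb E[\varpi(X,X')1_{X\ne X'}]$ is at most $1+b\sqrt R$ in the first case, and at most $1-\eta_0/2$ in the second. So there are constants $c,C_3>0$ such that, for every pair,
$$\mathbb E[\varpi(X,X')1_{X\ne X'}]\le e^{-ct_0}\varpi(x,x'),\qquad e^{ct_0}\le C_3\,\varpi(x,x'),\qquad t_0\ge1.$$

We claim that $\mathsf d_t\le C_3e^{-ct}\varpi$ for all $t$, and argue by induction on $\lceil t\rceil$. If $t\le t_0$, the claim follows from $\mathsf d_t\le1$. If $t>t_0$, it follows from
$$\mathsf d_t(x,x')\le\mathbb E[\mathsf d_{t-t_0}(X,X')1_{X\neq X'}]$$
and the induction hypothesis.

Finally, integrate $x'$ against an invariant measure $\mu$, using $V\in L^1(\mu)$ from part (c). This gives the stated rate, and therefore uniqueness. ∎

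## 7. Proof of Proposition 2

Part 1 follows from Lemma 3, since $\mathcal C\subset L^\infty$ when $\beta=0$. In part 2, the matrix $\mathbb E(z_N\otimes z_N)$ is constant in space, so its divergence vanishes.

For part 3, put $z^\varepsilon=\varrho_\varepsilon*z$. Then $\mathbb E\langle z^\varepsilon-z,\phi\rangle^2\le C\varepsilon^{4\delta}\|\phi\|^2_{H^{\theta-1}}$, with $\theta$ as in Lemma 3. By the proof of that lemma, the centred squares of $z^\varepsilon$ and of $z_J$ have the same limit. The terms containing $v$ converge by the product estimate leading to (2.2). It therefore suffices to show that
$$\mathbb E(z^\varepsilon\otimes z^\varepsilon)=a_\varepsilon\,\mathrm{Id}+\mathsf m+o(1)\quad\text{in }L^1_{\rm loc}(D),\tag{7.1}$$
with constants $a_\varepsilon$ and a matrix field $\mathsf m\in L^2(D)$. We can then define $\langle\bar{\mathfrak c},\phi\rangle=-\int\mathsf m:\nabla\phi$.

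Call a covariance operator *regular* if it has the form $\int\psi_\omega\otimes\psi_\omega\,d\omega$, over some measure space, with $\int|\psi_\omega|^2d\omega\in L^2(D)$. By convergence of mollifiers for Hilbert-valued $L^2$ functions, the mollified diagonal of a regular operator converges in $L^1_{\rm loc}(D)$ to an element of $L^2(D)$.

The covariance of $z$ is $\frac{\sigma^2}2A^{-1-r}$. The operator $A^{-1-r}-(1+A)^{-1-r}$ is regular, because $\sum_k\lambda_k^{-2-r}\|e_k\|_{L^4}^2<\infty$. Let $A_*$ be the Stokes operator on $\mathbb T^2$, with constant fields included. The mollified diagonal of $(1+A_*)^{-1-r}$ is a constant multiple of the identity, by invariance under translations and quarter turns. So (7.1) follows once we show that
$$(1+A_*)^{-1-r}-(1+A)^{-1-r}$$
is regular.

For $m\ge1$, give the solenoidal fields in $H^1(\mathbb T^2)$ the squared norm $\|\nabla\psi\|^2+m\|\psi\|^2$. Then
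$$(m+A_*)^{-1}-(m+A)^{-1}=\sum_j\psi_j\otimes\psi_j,$$
where $(\psi_j)$ is an orthonormal basis of the orthogonal complement of $\mathcal H^1$.

A unit vector $\psi$ in this complement solves $(m-\Delta)\psi+\nabla\mathsf q=0$ in $D$, with $\mathsf q$ harmonic. Hence $\psi$ is the sum of a harmonic field and a solution of $(m-\Delta)\phi=0$. Let $x\in D$ and $d=\operatorname{dist}(x,\partial D)$. For $t<d$, the mean of $\psi$ over the circle of radius $t$ about $x$ has the form
$$\bar\psi(t)=\mathsf a+\mathsf b\,I_0(\sqrt m\,t),$$
where $I_0$ is the modified Bessel function. Since $I_0$ is increasing and convex, $|\psi(x)-\bar\psi(t)|\le|\bar\psi(2t)-\bar\psi(t)|$.

Fix $\vartheta\in(-r,\frac14)$. Average over $t\in(d/4,d/2)$, and apply the Hölder and Gagliardo–Nirenberg inequalities:
$$|\psi(x)|\le Cd^{-2}\int_{|x'-x|<d}|\psi|\le Cd^{-\vartheta}\|\psi\|_{L^{2/\vartheta}}\le C(md^2)^{-\vartheta/2}.$$
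This holds for every unit vector in the complement, so $\sum_j|\psi_j(x)|^2\le C(md^2)^{-\vartheta}$. Since $D$ is Lipschitz and $4\vartheta<1$, we have $d^{-2\vartheta}\in L^2(D)$.

For $r=0$, take $m=1$. For $r<0$, use
$$(1+A)^{-1-r}=c_r\int_1^\infty(m-1)^{-1-r}(m+A)^{-1}dm$$
and the same formula for $A_*$. The integral $\int_1^\infty(m-1)^{-1-r}m^{-\vartheta}dm$ is finite because $\vartheta>-r$. This proves (7.1). ∎
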